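# Perfect matchings in random k-out hypergraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let each vertex of an $r$-uniform hypergraph choose $k$ random edges containing it. For the complete and the complete $r$-partite hypergraph, we show that a bounded number of choices gives a perfect matching with high probability. This proves both conjectures of Devlin and Kahn on this model. The least such $k$ is $e^{r-1}/r+O(r^2)$. We then show that a bounded number of choices suffices in every host whose minimum degree exceeds the Dirac threshold by a constant fraction. The main tool is a second moment argument with signed weights.

## 1. Introduction

An *$r$-graph* is an $r$-uniform hypergraph. Given a host $r$-graph $G$, let $G_k$ be the random subgraph in which every vertex independently chooses $k$ uniformly random edges containing it. We choose with replacement; by an obvious coupling, our positive results also hold without replacement. "Whp" means with probability tending to 1 as the number of vertices grows, uniformly over the host.

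The point of this model is that it has no isolated vertices, so spanning structures can appear with only linearly many edges. For graphs they do. Two choices give a perfect matching in $K_{n,n}$ (Walkup [18]) and in $K_{2n}$ (Frieze [10]), and three give a Hamilton cycle in $K_n$ (Bohman and Frieze [3]). Frieze and Johansson [11] introduced general hosts. They proved that $G_k$ is whp Hamiltonian if $\delta(G)\ge(1/2+\varepsilon)n$ and $k\ge k(\varepsilon)$.

For $r\ge3$, the best previous results were the following.

* Johansson, Kahn and Vu [12] solved Shamir's problem: $O(n\log n)$ random edges give a perfect matching. Kahn [13] proved the hitting time version.
* Pham, Sah, Sawhney and Simkin [16] and Kang, Kelly, Kühn, Osthus and Pfenninger [14] extended [12] to hosts above the Dirac threshold. These results show that $k=O(\log n)$ suffices.
* Cooper, Frieze, Molloy and Reed [5] found perfect matchings in random *regular* $r$-graphs of bounded degree.
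* Devlin and Kahn [6] conjectured that a constant $k=k(r)$ suffices for the complete and the complete $r$-partite host. They noted that both statements are "likely to be difficult", since either implies the solution of Shamir's problem. They proved the *fractional* relaxations, with $k=(2r^2)^r$ and $k\approx r^{4r}$ respectively.

We prove both conjectures and locate the least $k$ up to an additive $O(r^2)$.

**Theorem 1.** *There is an absolute constant $C$ with the following property. Fix $r\ge2$ and $k$. Let $G$ be the complete $r$-graph on $n$ vertices, where $r\mid n$, or the complete $r$-partite $r$-graph with parts of size $n$.*

1. *If $k\ge e^{r-1}/r+Cr^2$, then whp $G_k$ has a perfect matching.*
2. *If $k<e^{r-1}/r$, then whp it has none.*

Part 2 is a first moment calculation; part 1 is the new statement.

Our second theorem treats general hosts. For $1\le d<r$, let $\delta_d(G)$ be the least number of edges containing a given $d$-set. The *Dirac threshold* $\mu_d(r)$ is the infimum of those $\mu$ for which every sufficiently large $n$-vertex $r$-graph with $r\mid n$ and $\delta_d\ge\mu\binom{n-d}{r-d}$ has a perfect matching. For example, $\mu_{r-1}(r)=1/2$ [17].

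**Theorem 2.** *For all $1\le d<r$ and $\varepsilon>0$ there is a constant $k$ such that the following holds. If $G$ is an $n$-vertex $r$-graph with $r\mid n$ and $\delta_d(G)\ge(\mu_d(r)+\varepsilon)\binom{n-d}{r-d}$, then whp $G_k$ has a perfect matching.*

By definition, $\mu_d(r)$ cannot be lowered. Theorem 2 implies the result of [14, 16] for these hosts, because keeping each edge with probability $C'\log n/n^{r-1}$ gives a subgraph that can be coupled to contain $G_k$ whp.

We also obtain Hamilton cycles. A *loose* Hamilton cycle is a spanning cycle whose consecutive edges share exactly one vertex.

**Corollary 3.** *For each $r\ge3$ there is $k_1$ such that, for every fixed $D$, each increasing property that holds whp in the random $D$-regular $r$-graph holds whp in the $Dk_1$-out subgraph of the complete $r$-graph. In particular, when $(r-1)\mid n$, a bounded number of choices gives a loose Hamilton cycle whp.*

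**Method.** Conditioning on a given perfect matching distorts the degree distribution of $G_k$, which spoils the ordinary second moment method. We cancel this distortion by giving each matching an explicit weight, which may be negative (Section 2). Bourgain's theorem then upgrades positive probability to high probability (Section 3). The general plan of a weighted second moment followed by a sharp threshold theorem comes from work on random $k$-SAT [1, 8]. Sections 4 and 5 pass to quasirandom hosts and then to Dirac hosts. We use neither [12] nor the Kahn–Kalai theorem.

Throughout, $s=r-1$. The vertex that chooses an edge is its *owner*, and the other $s$ vertices are its *heads*. Auxiliary notation is local to each section.

## 2. A signed second moment

We treat both hosts at once. Let $q\in\{1,r\}$ and take parts $V_i$, $i\in\mathbb Z_q$, each of size $n=rm$. In the random hypergraph $H(k)$, every $v\in V_i$ owns $k$ labelled edges. Each edge has $s$ *slots*, and its $j$th slot is filled with an independent uniform vertex of $V_{i+j}$.

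For $q=r$ this is the partite model. For $q=1$ an edge may repeat a vertex. Such edges are not allowed in matchings, and resampling them gives the model on the complete $r$-graph. So it suffices to find perfect matchings in $H(k)$.

A *selection* $\sigma$ consists of a set $O$ with $m$ vertices in each part, and one of the $k$ edge labels at each vertex of $O$. It is a perfect matching exactly when, for each $i$, the $sm$ selected slots pointing to $V_i$ fill $V_i\setminus O$ bijectively.

Let $j_O(v)$ count the slots filled with $v$ among **all** edges owned by vertices of $O$. Define
$$
Y=\sum_{\sigma}\mathbf 1[\sigma\text{ is a perfect matching}]\prod_{v\in O}\Bigl(1-\frac{j_O(v)}k\Bigr).
$$

**Proposition 4.** *There is an absolute constant $C$ such that, for fixed $k\ge e^s/r+Cr^2$ and large $m$, we have $\mathbb EY>0$ and $\mathbb EY^2=O((\mathbb EY)^2)$.*

By Cauchy–Schwarz, $\mathbb P(Y\ne0)\ge(\mathbb EY)^2/\mathbb EY^2$. So the proposition gives a perfect matching with probability bounded away from zero.

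By enlarging $C$, we may assume that $k\ge r^a$ for any absolute constant $a$ we need. Constants in $O(\cdot)$ and $\Theta(\cdot)$ may depend on $r$ and $k$. Put
$$
L(x)=x\log x,\qquad h(x,y)=x\log\frac xy-x+y,\qquad \ell=\log\Bigl(1-\frac1k\Bigr),\qquad \rho=\frac{ks}r,
$$
with $L(0)=h(0,0)=0$.

### 2.1 The first moment

If $D$ balls are thrown independently into $n$ bins, and bin $v$ receives $j_v$ balls, then
$$
\mathbb E\prod_v f_v(j_v)=\frac{D!}{n^D}[z^D]\prod_v\sum_{j\ge0}f_v(j)\frac{z^j}{j!}.\tag{1}
$$
The same formula holds for several classes of balls, with one variable per class.

The unselected edges owned by $O$ send $D=sm(k-1)$ slots to each part. Hence $\mathbb EY=(X_1W_1)^q$, where
$$
X_1=\frac{n!\,k^m}{m!\,n^{sm}},\qquad W_1=\frac{D!}{n^D}[z^D]\varphi(z)^m,\qquad \varphi(z)=e^{rz}(1-z/k).
$$
For $z=\rho e^{i\theta}$ we have $|1-z/k|^2=r^{-2}+2\rho(1-\cos\theta)/k$. Therefore
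$$
|\varphi(z)|\le\varphi(\rho)\exp\bigl(-(r-r^2/k)\rho(1-\cos\theta)\bigr).
$$
Also $\log(\varphi(z)/\varphi(\rho))=is(k-1)\theta-s(k-r)\theta^2/2+O(\theta^3)$. Since $k>r$, Cauchy's formula and Laplace's method give
$$
[z^D]\varphi^m\sim\frac{\varphi(\rho)^m\rho^{-D}}{\sqrt{2\pi ms(k-r)}}.
$$
By Stirling's formula, $W_1>0$ and
$$
W_1=\Theta\bigl(r^{-m}e^{sm\,h(k-1,k)}\bigr).\tag{2}
$$

### 2.2 Pairs of selections

Take selections $\sigma,\sigma'$ with owner sets $O,O'$. In part $V_i$, let $b_i$ common owners select the same edge and $c_i$ common owners select different edges. Put $d_i=m-b_i-c_i$. We call $(b_i,c_i)_i$ the *profile* of the pair.

Fix $i$ and drop the subscript. A bar denotes the average over the indices $i-1,\dots,i-s$, so bars have no effect when $q=1$. The relevant slots pointing to $V_i$ are:

* $s\bar b$ slots of shared selected edges;
* for each of $\sigma,\sigma'$, a further $w=s(\bar c+\bar d)$ selected slots, of which the $s\bar c$ with owner in $O\cap O'$ are called *marked*;
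* $D_0=s((k-1)\bar b+(k-2)\bar c)$ unselected slots with owner in $O\cap O'$;
* $D_1=D_2=s(k-1)\bar d$ unselected slots with owner in $O\setminus O'$ and in $O'\setminus O$, respectively.

The number of ways to choose the two selections within $V_i$ is
$$
\frac{n!}{b!\,c!\,d!^2\,(sm-d)!}\,k^{2m-b}(1-1/k)^c.
$$
The selected slots pointing to $V_i$ are filled as both matchings require with probability
$$
\frac{(sm-d)!}{(w-d)!}\cdot\frac{w!^2}{n^{2sm-s\bar b}},
$$
interpreted as zero if $d>w$. The product of these two expressions, divided by $X_1^2$, is
$$
T_i=\frac{m!^2\,w!^2\,n^{s\bar b}\,k^{-b}(1-1/k)^c}{n!\,b!\,c!\,d!^2\,(w-d)!}.
$$
Let $Q_i$ be the expected product of the weight factors at vertices of $V_i$, given that both selections are perfect matchings. Slots pointing to different parts are independent, so
$$
\frac{\mathbb EY^2}{(\mathbb EY)^2}=\sum_{\text{profiles}}\ \prod_i\frac{T_iQ_i}{W_1^2}.\tag{3}
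$$

Write $(\beta,\gamma,\delta,\omega)=(b,c,d,w)/m$ and $\alpha=\beta+\gamma$. Thus $\delta=1-\alpha$ and $\omega=s(1-\bar\beta)$. Let $y=s\bar c/w$, with $y=0$ if $w=0$. Stirling's formula gives $T_i\le m^{O(1)}e^{m(f_i+\gamma\ell)}$, where
$$
f_i=s\bar\beta(1+\log r)-\beta\log k-L(r)-L(\beta)-L(\gamma)-2L(\delta)+2L(\omega)-L(\omega-\delta).
$$
The prefactor is $O(1/m)$ when $\beta,\gamma,\delta,\omega-\delta$ are bounded away from zero.

**Lemma 5.** *Uniformly over profiles, $e^{m\gamma\ell}|Q_i|/W_1^2=O(e^{mR_i})$, where*
$$
\begin{aligned}
R_i={}&(\gamma+2s\bar\gamma)\ell+2\delta\log\Bigl(1-\frac{sy}{k-1}\Bigr)+2(\omega-\delta)\log\Bigl(1+\frac y{k-1}\Bigr)\\
&+s\,h\bigl((k-2)\bar\alpha+\bar\beta,\;k\bar\alpha\bigr)-2s\bar\alpha\,h(k-1,k)+\alpha\log\Bigl(1+\frac{rs\bar\alpha}k\Bigr).
\end{aligned}
$$

*Proof.* Vertices of $O\cap O'$ fill no selected slot. A vertex $v\in O\setminus O'$ fills exactly one selected slot. That slot belongs to $\sigma'$, and it contributes to $j_O(v)$ exactly when it is marked.

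Let $N$ count the vertices of $V_i\cap(O\setminus O')$ that fill a marked slot, and define $N'$ symmetrically. These are independent hypergeometric variables: each counts the marked items among $d$ draws from $w$ items, of which $wy$ are marked.

Condition on the selected slots. Put $u=(z_0+z_1)/k$ and $u'=(z_0+z_2)/k$. By (1), the expected weight is
$$
\prod_{j=0}^2\frac{D_j!}{n^{D_j}}\cdot[z_0^{D_0}z_1^{D_1}z_2^{D_2}]\;e^{n(z_0+z_1+z_2)}P(z),
$$
where
$$
P=\Bigl((1-u)(1-u')+\frac{z_0}{k^2}\Bigr)^{b+c}(1-u)^{d-N}\Bigl(1-\frac1k-u\Bigr)^{N}(1-u')^{d-N'}\Bigl(1-\frac1k-u'\Bigr)^{N'}.
$$

We integrate over $z_j=\rho_je^{i\theta_j}$, with $\rho_0=\rho\bar\alpha$ and $\rho_1=\rho_2=\rho(1-\bar\alpha)$. If $\rho_j=0$, then $D_j=0$ and we simply set $z_j=0$. Let $\Delta=\sum_j\rho_j(1-\cos\theta_j)$. Then $|u|\le s/r$ and $\operatorname{Re}u\ge s/r-\Delta/k$. So for $t\in\{1,1-1/k\}$,
$$
|t-u|^2\le(t-s/r)^2+2\Delta/k\le(t-s/r)^2e^{8r^2\Delta/k},
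$$
and likewise for $u'$. As $k\ge16r$, it follows that
$$
|P(z)|\le e^{n\Delta/2}\,r^{-2m}(1+rs\bar\alpha/k)^{b+c}\lambda^{N+N'},\qquad \lambda:=1-r/k.
$$
The exponential factor has modulus $e^{n\sum\rho_j-n\Delta}$. Hence the $j$th variable contributes at most
$$
\frac{D_j!\,e^{n\rho_j}}{(n\rho_j)^{D_j}}\int_{-\pi}^{\pi}e^{-n\rho_j(1-\cos\theta)/2}\,d\theta=O\bigl(e^{h(D_j,n\rho_j)}\bigr),
$$
where we used $D_j\le n\rho_j$. We obtain
$$
|Q_i|=O(1)\,r^{-2m}(1+rs\bar\alpha/k)^{b+c}\,(\mathbb E\lambda^N)^2\,e^{\sum_jh(D_j,n\rho_j)}.\tag{4}
$$

Next, $\mathbb E\lambda^N=\binom w{wy}^{-1}[t^{wy}](1+\lambda t)^d(1+t)^{w-d}$. For $0<y<1$, take $t=\frac{ky}{(k-1)(1-y)}$. The coefficient equals $t^{-wy}(1+\lambda t)^d(1+t)^{w-d}$ times a point probability for a sum of independent Bernoulli variables with variance $\Theta(wy(1-y))$. That probability is $O((1+wy(1-y))^{-1/2})$, which cancels the Stirling prefactor of the binomial coefficient. Thus
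$$
\mathbb E\lambda^N=O(1)\Bigl(1-\frac1k\Bigr)^{s\bar c}\Bigl(1-\frac{sy}{k-1}\Bigr)^d\Bigl(1+\frac y{k-1}\Bigr)^{w-d}.
$$
For $y\in\{0,1\}$ this holds with constant 1. Substitute it in (4), divide by the square of (2), and use that $h$ is homogeneous of degree one. ∎

### 2.3 The exponent

Let $F=\sum_i(f_i+R_i)$. This is a function of $x=(\beta_i,\gamma_i)_i$ on the polytope where all of $\beta_i,\gamma_i,\delta_i,\omega_i-\delta_i$ are nonnegative. Put $p=r(k-s)$, and let $x^*$ be the interior point with $\beta_i=1/p$ and $\gamma_i=(k-1)/p$ for every $i$.

**Lemma 6.** *There is $c=c(r,k)>0$ such that $F(x)\le-c|x-x^*|^2$ on the whole polytope.*

*Proof.* **Step 1: $F(x^*)=0$ and $\nabla F(x^*)=0$.** By cyclic symmetry, it suffices to work on the diagonal, where all parts have the same parameters. There we use coordinates $(\beta,y)$, so that $\alpha=\beta+(1-\beta)y$. We have
$$
F/q=A(\beta)+(1-\beta)\Phi(y)+J(\alpha,\beta),
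$$
where
$$
\begin{aligned}
A(\beta)={}&-\beta\log(\beta kr)+(s-1)L(1-\beta)+s\beta,\\
\Phi(y)={}&2L(s)-L(r)-L(y)-2L(1-y)-L(s-1+y)+(2s+1)y\ell\\
&+2(1-y)\log\bigl(1-\tfrac{sy}{k-1}\bigr)+2(s-1+y)\log\bigl(1+\tfrac y{k-1}\bigr),\\
J(\alpha,\beta)={}&s\,h((k-2)\alpha+\beta,k\alpha)-2s\alpha\,h(k-1,k)+\alpha\log(1+rs\alpha/k).
\end{aligned}
$$
At $x^*$ the following identities hold:
$$
y=\frac{k-1}{p-1},\qquad 1-y=\frac{s(k-r)}{p-1},\qquad s-1+y=\frac{s^2(k-s)}{p-1},
$$
$$
1-\frac{sy}{k-1}=\frac{r(k-r)}{p-1},\qquad 1+\frac y{k-1}=\frac p{p-1},
$$
$$
\frac{(k-2)\alpha+\beta}{k\alpha}=\Bigl(1-\frac1k\Bigr)^2,\qquad 1+\frac{rs\alpha}k=\beta kr=\frac k{k-s}.
$$
Put $\Lambda=\log\frac k{k-s}$, $\nu=(s-1)\log(1-\beta)$ and $\xi=\Lambda-2s\ell$. Substitution gives
$$
\begin{aligned}
A&=-\beta\Lambda+(1-\beta)\nu+s\beta, & A'&=-\Lambda-\nu,\\
\Phi&=-\nu-y\xi, & \Phi'&=-\xi,\\
J&=(\alpha-\beta)\xi+\beta\Lambda-s\beta, & \partial_\alpha J&=\xi,\qquad \partial_\beta J=2s\ell.
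\end{aligned}
$$
So the value $A+(1-\beta)\Phi+J$ is zero. The $y$-derivative $(1-\beta)(\Phi'+\partial_\alpha J)$ is zero. The $\beta$-derivative $A'-\Phi+(1-y)\partial_\alpha J+\partial_\beta J$ is also zero.

**Step 2: concavity near $x^*$.** Consider the region where $\beta_i\le1/(10r)$ and $1/(2r)\le\gamma_i\le3/4$ for all $i$. There $\gamma_i$, $\delta_i$, $\omega_i-\delta_i$ and $\bar\alpha_i$ are all at least $1/(5r)$. Write
$$
\sum_if_i=-\sum_i\bigl(L(\beta_i)+\beta_i\log k\bigr)+S.
$$
The function $S$ does not depend on $k$. For some $K=r^a\ge10r$, with $a$ absolute, the Hessian of $S$ has norm at most $K/2$ on this region, and that of $\sum R_i$ has norm at most $K/k$. For the first $h$-term of $R_i$, this follows from the expansion $h(t-v,t)=\sum_{j\ge2}v^j/(j(j-1)t^{j-1})$ with $t=k\bar\alpha$ and $v=2\bar\alpha-\bar\beta$. The $\gamma\gamma$-block of the Hessian of $S$ is diagonal, with entries at most $-1$.

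Put $\beta_0=1/(2K^2)$, and let $\mathcal B$ be the box where $\beta_i\le\beta_0$ and $1/(2r)\le\gamma_i\le3/4$ for all $i$. Inside $\mathcal B$, the second derivative of $F$ in a direction with $\beta$-component $u$ and $\gamma$-component $v$ is at most
$$
-2K^2|u|^2-|v|^2+K(|u|^2+|u||v|)+\frac Kk(|u|^2+|v|^2)\le-\tfrac12(|u|^2+|v|^2).
$$
Since $x^*\in\mathcal B$, Step 1 gives $F(x)\le-|x-x^*|^2/4$ on $\mathcal B$.

**Step 3: outside $\mathcal B$, $F$ is at most a negative constant.** Since $h(x,y)\le(x-y)^2/y$, we have $|R_i|\le C_1r^2/k$ everywhere, with $C_1$ absolute.

Let $B$ be the average of all the $\beta_i$. For each $i$, the table $\begin{pmatrix}\gamma&\delta\\ \delta&\omega-\delta\end{pmatrix}$ has margins $1-\beta$ and $\omega$, and total $\tau=r(1-B)$. Summing $h(\text{entry},\ \text{row sum}\cdot\text{column sum}/\tau)$ over its four entries gives
$$
I_i:=L(\gamma)+2L(\delta)+L(\omega-\delta)+L(\tau)-2L(\omega)-2L(1-\beta)\ \ge\ h\bigl(\gamma,(1-\beta)^2/\tau\bigr)\ge0.
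$$
(If $\tau=0$, then $I_i=0$.) Insert $I_i$ in $f_i$, and apply Jensen's inequality to the convex function $L(\beta)+2L(1-\beta)$. This yields
$$
F/q\le A(B)-\frac1q\sum_iI_i+\frac{C_1r^2}k.\tag{5}
$$
Since $L(1-B)\le-B(1-B)$, we also have
$$
A(B)\le B\chi(B),\qquad \chi(B):=1+(s-1)B-\log(Bkr).
$$
The function $\chi$ is convex. Put $B_0=\beta_0/r$.

*Suppose $B\le B_0$.* Then every $\beta_i\le\beta_0$, so some $\gamma_i$ lies outside $[1/(2r),3/4]$. Meanwhile $(1-\beta_i)^2/\tau\in[0.9/r,1.1/r]$. As $h(x,y)\ge(x-y)^2/2$ for $x,y\in[0,1]$, we get $I_i\ge0.08/r^2$. Also $A(B)\le B(2-\log(Bkr))\le e/(kr)$. So (5) gives $F/q\le-0.04/r^3$.

*Suppose $B\ge B_0$.* We have $\chi(B_0)\le-1$ and
$$
\chi(1)=\log\frac{e^s}{kr}\le\frac{e^s}{kr}-1\le-\frac{Cr^2}k.
$$
By convexity, $A(B)\le-B_0/2$ on $[B_0,1/2]$ and $A(B)\le-Cr^2/(2k)$ on $[1/2,1]$. For large $C$, (5) again bounds $F$ by a negative constant. ∎

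*Proof of Proposition 4.* Apply Lemmas 5 and 6 to (3). Profiles outside a small fixed neighbourhood of $x^*$ contribute $o(1)$. The rest contribute at most $O(m^{-q})\sum_xe^{-cm|x-x^*|^2}$, where $x$ runs over $m^{-1}\mathbb Z^{2q}$. This is $O(1)$. ∎

## 3. From positive probability to high probability

Let $f$ be a $\{0,1\}$-valued function of independent, identically distributed variables $\xi_v$ taking finitely many values. Its *total influence* is $\sum_v\mathbb P(\text{resampling }\xi_v\text{ changes }f)$.

**Bourgain's theorem** ([8, Appendix]; for general product spaces see [15, §10.5]). *For all $c,I>0$ there are $\tau,B>0$ such that the following holds. If $c\le\mathbb Ef\le1-c$ and the total influence is at most $I$, then with probability at least $\tau$ there is a set $S$ with $|S|\le B$ and $|\mathbb E[f\mid\xi_S]-\mathbb Ef|\ge\tau$.*

In [15] this is stated for $\operatorname{Var}f\ge0.01$. The form above follows by applying it to the AND or the OR of boundedly many independent copies of $f$.

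**Proposition 7.** *If $H(k_0)$ has a perfect matching with probability bounded away from zero, then $H(k_0+3)$ has one whp.*

*Proof.* Suppose not, and pass to a subsequence along which both probabilities lie in $[c,1-c]$.

Consider the following intermediate model. Independently, each vertex is *poor* with probability $n^{-2/3}$ and receives a *bonus* with probability $t$. Vertex $v$ owns $l_v=k_0$ edges if it is poor and $l_v=k_0+2$ otherwise, plus one more if it has a bonus. Let $\xi_v$ be its list of edges. After identifying each part with $[n]$, the $\xi_v$ are identically distributed.

Let $f$ indicate that there is a perfect matching. Then $p(t):=\mathbb Ef\in[c,1-c]$. Choose $t\in[1/3,2/3]$ with $p'(t)\le3$, and write $p=p(t)$.

**The total influence is bounded.** Fix all lists except $\xi_v$. If they already contain a perfect matching, put $\theta_v=0$. Otherwise let $\theta_v$ be the probability that one random edge owned by $v$ completes one. A matching uses at most one edge owned by $v$, so Russo's formula gives
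$$
p'(t)=\sum_v\mathbb E[\theta_v(1-\theta_v)^{l_v}].
$$
Resampling $\xi_v$ changes $f$ from 0 to 1 with probability at most $(k_0+3)\mathbb E[\theta_v(1-\theta_v)^{l_v}]$. The reverse change is equally likely. So the total influence is at most $6(k_0+3)$.

A *pattern* is an event $\xi_S=x_S$ with $|S|$ bounded. We view it as a hypergraph, and count its cycles in the vertex–edge incidence multigraph. Call it *tame* if, in each component, the number $a$ of independent cycles and the number $b$ of poor vertices of $S$ satisfy $a+b\le1$. A given connected shape occurs $O(n^{1-a-2b/3})$ times in expectation. So whp every pattern that occurs with $|S|\le B$ is tame.

We will show that $f$ has conditional mean $p+o(1)$ on every tame pattern, contradicting Bourgain's theorem. All the estimates below are uniform over patterns of bounded size.

**(a) Conditioning on the list lengths of boundedly many vertices changes $\mathbb Ef$ by $o(1)$.** By symmetry, the mean of $f$ given all lengths depends only on the number of vertices of each length in each part. These counts are multinomial, with all means tending to infinity. The conditioning therefore changes their law by $o(1)$ in total variation.

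**(b) Every pattern has conditional mean at most $p+o(1)$.** Let $H$ be an unconditioned sample, and add the edges of the pattern to it. If this creates a perfect matching, then for one of the boundedly many matchings $N$ in the pattern,
$$
H\text{ has no perfect matching, but }H-V(N)\text{ has one}.\tag{6}
$$
By symmetry, the probability of (6) changes by $o(1)$ if we give the edges of $N$ fresh random heads. Deleting the bonus edges of the owners of $N$ preserves (6), and the fresh edges may then serve as their bonus edges. So (6) has probability at most
$$
\mathbb E[f\mid\text{all these owners have a bonus}]-\mathbb E[f\mid\text{none has}]+o(1).
$$
This is $o(1)$ by (a).

**(c) Every tame pattern has conditional mean at least $p-o(1)$.** We first delete some edges from the pattern.

Root each tree component at its poor vertex, or arbitrarily if it has none. In each unicyclic component, delete the edges on the cycle, and root each resulting tree at its unique vertex lying in a deleted edge. Then, in every rooted tree, delete each edge whose owner is not its vertex nearest the root.

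Every vertex loses at most two edges from its list, and poor vertices lose none. So the result is another pattern $x'_S$, whose conditional mean is no larger. It is a forest in which no vertex is a head twice. Call the vertices of $S$ that are not heads *sources*. Every vertex of $S$ that was poor or lost an edge is a source.

Condition on the sources having their list lengths from $x'_S$. By (a), the mean of $f$ is now $p+o(1)$. Reveal the lists of the sources, and explore outwards following the shape of $x'_S$: reveal the list of a head exactly when the corresponding head of $x'_S$ lies in $S$. Stop with failure if a list has the wrong length or a head is not a new vertex.

Each required length has probability at least $1/4$, so the exploration succeeds with probability bounded away from zero. Every outcome is a pattern, and so has conditional mean at most $p+o(1)$ by (b). All successful outcomes are isomorphic to $x'_S$. Since the average over outcomes is $p+o(1)$, the conditional mean on $x'_S$ is at least $p-o(1)$. ∎

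*Proof of Theorem 1.* Let $k_0$ be the least integer allowed in Proposition 4. When $r\mid n$, Proposition 7 shows that $k_0+3$ choices suffice.

In the partite case with $n\equiv j\pmod r$, $0<j<r$, take the first edges of $j$ fixed vertices. Whp they are disjoint; delete their vertices. Any other edge meets the deleted set with probability $O(1/n)$, so whp no remaining vertex loses two edges. Given which edges are lost, the others are independent and uniform in the remaining host. Thus
$$
k_1:=k_0+4
$$
choices always suffice. Enlarging $C$ proves part 1.

For part 2, each edge appears with probability at most $rk/\Delta$, where $\Delta$ is the vertex degree of the host. Disjoint edges appear independently. By Stirling's formula, the expected number of perfect matchings is at most $n^{O(1)}(rk/e^s)^{|V(G)|/r}=o(1)$. ∎

*Proof of Corollary 3.* Assume $r\mid Dn$. Generate $H(k_1)$, with $q=1$, on $[n]\times[D]$. Whp it has a perfect matching; choose one, $M$, uniformly. By symmetry, $M$ is a uniform partition into $r$-sets. Its projection to $[n]$ is therefore the configuration model for $D$-regular $r$-graphs.

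Since $r\ge3$, whp this projection has no repeated edge. Conditioned on being simple, it is a uniform $D$-regular $r$-graph. So whp it either has the given property or has an edge with a repeated vertex.

Now condition on no edge of $H(k_1)$ projecting to an edge with a repeated vertex. This event has probability bounded away from zero. Under it, $H(k_1)$ projects exactly to the $Dk_1$-out model on $[n]$, which therefore has the property whp.

Finally, for large fixed $D$, the random $D$-regular $r$-graph whp has a loose Hamilton cycle when $(r-1)\mid n$ and $r\mid Dn$ [2, Theorem 1.1]. Take $D$ to be a large multiple of $r$. ∎

## 4. Quasirandom hosts

Give $U_1\times\dots\times U_r$ the uniform probability measure, with inner product $\langle\cdot,\cdot\rangle$. The *marginals* of a function $f$ are the values $\mathbb E[f\mid x_i=v]$. Its *cut norm* is
$$
\|f\|_\square=\max_{a_i:U_i\to[-1,1]}\Bigl|\mathbb E f(x)\prod_ia_i(x_i)\Bigr|.
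$$
A *regular weight* is a function $g\ge0$ whose marginals all equal 1. It defines, for each vertex $v$, a distribution $\nu_v$ on the transversal edges through $v$, proportional to $g$.

**Proposition 8.** *For all $r,D$ there is $\eta>0$ such that the following holds. Let $|U_1|=\dots=|U_r|=n$, and let $g\le D$ be a regular weight with $\|g-1\|_\square\le\eta$. If every vertex $v$ chooses $k_1$ independent edges from $\nu_v$, then whp there is a perfect matching.*

Let $\pi$ consist of independent uniform permutations of the parts, and write $f^\pi=f\circ\pi$.

**Lemma 9.** *For all $r,D,\theta>0$ there is $\eta>0$ such that the following holds for parts of size $n$. If $|f|\le D$, all marginals of $f$ vanish, and $\|f\|_\square\le\eta$, then $\mathbb E_\pi\exp(\theta n\langle f,f^\pi\rangle)=O(1)$.*

*Proof of Proposition 8.* Relabel the parts at random. The likelihood ratio with respect to the uniform partite model becomes $Z=\mathbb E_\pi\prod_eg(\pi e)$, the product being over all chosen edges. Put $f=g-1$. In the uniform model, the AM–GM inequality within each part gives
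$$
\mathbb EZ^2=\mathbb E_\pi\prod_i\prod_{v\in U_i}\mathbb E[gg^\pi\mid x_i=v]^{k_1}\le\mathbb E_\pi\bigl(1+\langle f,f^\pi\rangle\bigr)^{k_1rn}.
$$
This is $O(1)$ by Lemma 9. Having no perfect matching is invariant under relabelling, and has probability $o(1)$ in the uniform model. Cauchy–Schwarz finishes the proof. ∎

*Proof of Lemma 9.* Let $P_i$ average over coordinate $i$, and put $f_S=\prod_{i\in S}(1-P_i)\prod_{i\notin S}P_if$. Then $\langle f,f^\pi\rangle=\sum_{|S|\ge2}\langle f_S,f_S^\pi\rangle$. Passing from $f$ to $f_S$ multiplies the supremum and cut norms by at most $2^r$. By Hölder's inequality, rescaling, and a change of $\theta$, we may assume that $|f|\le1$ and $P_1f=P_2f=0$.

**Step 1: large deviations.** We claim that, given $\zeta\in(0,1)$ and $C'>0$, if $\eta$ is small enough then every fixed function $F$ with $|F|\le1$ satisfies
$$
\mathbb P(\langle F,f^\pi\rangle\ge\zeta)\le e^{-C'n}.\tag{7}
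$$

Identify each part with $\mathbb Z_n$. For a constant $T$, consider the edges $(x,x+t,\dots,x+st)$ with $x\in\mathbb Z_n$ and $1\le t\le T$. For large $n$ they form a $T$-regular hypergraph in which two edges share at most one vertex.

The quantity $Tn\langle F,f^\pi\rangle$ is the average of $\sum_{e\in\mathcal L}F(e)f(\pi e)$ over all relabelled copies $\mathcal L$ of this hypergraph. Put $\lambda=\zeta/2$. Jensen's inequality and the bound $e^x\le e^{x^2}(1+x)$, valid for $|x|\le1/2$, give
$$
\mathbb Ee^{\lambda Tn\langle F,f^\pi\rangle}\le e^{\lambda^2Tn}\max_{\mathcal L}\mathbb E\prod_{e\in\mathcal L}\bigl(1+\lambda F(e)f(\pi e)\bigr).
$$
The product is nonnegative. So we may replace the permutations by uniformly random maps, at the cost of a factor $e^{rn}$.

Now expand the product. Any subfamily of $j$ edges contains at least $j/(rT)^2$ disjoint edges, no two of which meet a common edge. Condition on the images of all vertices outside these chosen edges. Every other edge then contributes a function of at most one remaining variable, bounded by 1. The expectation factorises over the chosen edges, and each factor has absolute value at most $\eta$.

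The expected product is therefore at most $(1+\eta^{1/(rT)^2})^{Tn}$, which is at most $e^n$ for small $\eta$. By Markov's inequality, the probability in (7) is at most $\exp((r+1-\zeta^2T/4)n)$. Choosing $T$ large, and then $\eta$ small, proves (7).

**Step 2: symmetrisation.** In each of $U_1$ and $U_2$, independently choose $N=\lfloor n/2\rfloor$ disjoint ordered pairs at random. For chosen pairs $a=(a_0,a_1)$ in $U_1$ and $b=(b_0,b_1)$ in $U_2$, and $z\in U_3\times\dots\times U_r$, put
$$
\Delta f(a,b,z)=\sum_{i,j\in\{0,1\}}(-1)^{i+j}f(a_i,b_j,z),\qquad M_{ab}=\mathbb E_z\bigl[\Delta f(a,b,z)\,\Delta f^\pi(a,b,z)\bigr].
$$
Then $|M_{ab}|\le16$. Since $P_1f=P_2f=0$, the mean of $\sum_{a,b}M_{ab}$ over the pairings is $\kappa^2n^2\langle f,f^\pi\rangle$, where $\kappa=2N/(n-1)\ge1$.

Precomposing $\pi$ with the transposition of a chosen pair preserves its law and negates a row or column of $M$. So Jensen's inequality gives
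$$
\mathbb Ee^{\theta n\langle f,f^\pi\rangle}\le\mathbb E\exp\bigl(\theta'\epsilon^{\mathsf T}M\epsilon'/n\bigr),\tag{8}
$$
where $\theta'=\theta/\kappa^2\le\theta$ and $\epsilon,\epsilon'$ are independent uniform sign vectors.

For fixed pairings and signs, $\epsilon^{\mathsf T}M\epsilon'=4n^2\langle F,f^\pi\rangle$ for some $|F|\le1$ that does not depend on $\pi$. By (7), outside an event of probability $2^ne^{-C'n}$, all sign vectors satisfy $\epsilon^{\mathsf T}M\epsilon'\le4\zeta n^2$. The exponent in (8) never exceeds $4\theta n$. So the exceptional event contributes at most 1 if $C'=4\theta+1$.

Off that event, every singular value $\sigma_j$ of $M$ satisfies
$$
\sigma_j^2\le\|M^{\mathsf T}M\|_{\infty\to\infty}\le16\|M\|_{\infty\to1}\le64\zeta n^2.
$$
Choose $\zeta$ with $64\zeta\theta^2\le1/2$. Since $\cosh x\le e^{x^2/2}$, replacing the signs by standard Gaussians can only increase the expectation. Given $M$, that expectation is thus at most
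$$
\prod_j\bigl(1-\theta^2\sigma_j^2/n^2\bigr)^{-1/2}\le\exp\Bigl(\frac{\theta^2}{n^2}\sum_{a,b}M_{ab}^2\Bigr)\le e^{64\theta^2}.\qquad∎
$$

## 5. Dirac hosts

We now prove Theorem 2. We set aside boundedly many quasirandom cells, cover everything else, and finish inside the cells using Proposition 8. The difficulty is that covering a vertex destroys choices made by other vertices, so we must control the resulting cascade.

Call an $N$-vertex $r$-graph *$\varepsilon$-Dirac* if $\delta_d\ge(\mu_d(r)+\varepsilon)\binom{N-d}{r-d}$. By averaging, its vertex degrees are at least $\varepsilon\binom{N-1}s$. We write $x\ll y$ when $x$ is chosen sufficiently small in terms of $y$ and the earlier constants.

### 5.1 Three lemmas on dense hypergraphs

The first two lemmas are standard. The use of random subsets follows Ferber and Kwan [7]; see also [14].

**Lemma 10.** *Fix $\varepsilon$ and $j$. Split the vertices of an $\varepsilon$-Dirac $r$-graph into $j$ equal classes. From each class, draw a prescribed number, between $Q-r$ and $Q$, of independent uniform vertices. If $Q$ is large and the graph is large in terms of $Q$, then with probability arbitrarily close to 1 the vertices drawn are distinct and induce an $\varepsilon/2$-Dirac graph.*

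*Proof.* Condition on $d$ distinct sampled vertices. Their normalised degree in the sample has mean at least $\mu_d(r)+\varepsilon-o(1)$. Changing another sampled vertex alters it by $O(1/Q)$. The bounded differences inequality gives failure probability $e^{-\Omega(Q)}$, and there are $O(Q^d)$ sets to consider. ∎

A *cell* is an $r$-tuple of disjoint vertex sets of equal size, called *clusters*. If $G$ has density $p>0$ on their product, put $g_0=\mathbf 1_G/p$ there. The cell is *$(\eta,\rho)$-good* if $p\ge\rho$, $\|g_0-1\|_\square\le\eta$, and all marginals of $g_0$ are within $\eta$ of 1.

**Lemma 11.** *For all $\varepsilon,\eta>0$ there is $L$ such that every large $\varepsilon$-Dirac graph has at most $L$ disjoint $(\eta,\varepsilon/4)$-good cells, with all clusters of equal size, that cover all but an $\eta$-fraction of its vertices.*

*Proof.* Take $\eta'\ll1/Q\ll\eta,\varepsilon$ with $r\mid Q$. The weak hypergraph regularity lemma [4] partitions all but an $\eta'$-fraction of the vertices into $t$ equal classes, where $1/\eta'\le t\le t_1(\eta')$. All but $\eta't^r$ of the $r$-tuples of classes are *regular*, meaning that $\mathbf 1_G$ is within $\eta'$ of its density in cut norm.

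Averaging $d$-degrees shows that the tuples of density at least $\varepsilon/3$ form an $\varepsilon/2$-Dirac $r$-graph on the classes. Split the classes randomly into $Q$-sets, discarding fewer than $Q$. By Lemma 10, for some outcome all but an $\eta/3$-fraction of these sets are $\varepsilon/4$-Dirac and contain only regular tuples. Take a perfect matching of each such $Q$-set.

In each matched tuple, all but a $\sqrt{\eta'}$-fraction of each class has marginal within $\sqrt{\eta'}$ of the density. Delete that fraction from every class, including these atypical vertices. The resulting cells are good. ∎

**Lemma 12.** *For all $r$ and $\rho\in(0,1]$ there are $\eta_1,K_0>0$ such that the following holds for parts of arbitrary sizes. Suppose that $0\le g_0\le1/\rho$, that $\|g_0-1\|_\square\le\eta_1$, and that all marginals of $g_0$ are within $\eta_1$ of 1. If all marginals of $\tilde g$ are within $x$ of 1, then some $g$ with $|g-\tilde g|\le K_0xg_0$ has all marginals equal to 1.*

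*Proof.* Let $\Pi\psi=\sum_i\mathbb E[\psi\mid x_i]-s\,\mathbb E\psi$. This is the projection onto the space $\mathcal A$ of sums of one-variable functions, and it preserves marginals. On $\mathcal A$, define $\Gamma\psi=\Pi((g_0-1)\psi)$.

Every $\psi\in\mathcal A$ is the sum of the one-variable functions $\mathbb E[\psi\mid x_j]-\frac sr\mathbb E\psi$. Treating these separately gives
$$
\|\Gamma\psi\|_1=O(\eta_1\|\psi\|_\infty),\qquad \|\Gamma\psi\|_\infty=O(\eta_1\|\psi\|_\infty+\|\psi\|_1),
$$
with constants depending only on $r$ and $\rho$. The first bound uses the cut norm. The second uses the marginal condition for the terms with $i=j$, and $g_0\le1/\rho$ for the others.

In the supremum norm, it follows that $\|\Gamma\|=O(1)$ and $\|\Gamma^2\|=O(\eta_1)\le1/2$. So $1+\Gamma$ has the bounded inverse $(1-\Gamma)(1-\Gamma^2)^{-1}$. Take $g=\tilde g+g_0\cdot(1+\Gamma)^{-1}(1-\Pi\tilde g)$. Then $\Pi g=1$. ∎

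### 5.2 Preparing the host

Let $G$ be as in Theorem 2, with vertex set $V$. Choose constants
$$
1/k\ll\delta\ll\delta_0\ll1/a\ll1/\theta\ll\zeta\ll1/K\ll1/Q\ll1/L\ll\eta\ll\varepsilon,1/r.
$$
We show that $4k$ choices suffice.

Apply Lemma 11 with a parameter much smaller than $\eta$, and keep a random half of every cluster. Let $W$ be the union of the halves, and let $Z=V\setminus W$. By concentration, we can fix an outcome such that:

* $W$ is the union of at most $L$ cells, all $(\eta,\varepsilon/8)$-good, with clusters of equal size;
* $G[W]$ and $G[Z]$ are $\varepsilon/2$-Dirac;
* every $v\in V$ lies in $\Omega_{r,\varepsilon}(n^s)$ edges whose other vertices are all in $W$.

The *type* of an edge in $W$ is the multiset of clusters containing its vertices. A type is *dense* if $G$ has at least $\zeta n^r$ edges of that type. We need the following property.

**(Balancing.)** *For every $r$-set $X\subseteq W$ there is a list of at most $K$ dense types which, together with $X$, use every cluster exactly $Q$ times.*

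To see this, sample $Q-|X\cap U|$ vertices from each cluster $U$. The total is divisible by $r$. By Lemma 10 and the choice of $\zeta$, with positive probability the sample has a perfect matching and spans only edges of dense types. Take the types of that matching.

### 5.3 Three independent layers

**Layer 1 ($k$ choices).** A fixed family of $xn^r$ edges of $G$ is missed entirely with probability at most $e^{-kxn}$. There are $2^{rn}$ tuples $(A_1,\dots,A_r)$ of vertex sets. So whp, whenever at least $n^r/\sqrt k$ edges of $G$ have the form $\{v_1,\dots,v_r\}$ with $v_i\in A_i$, this layer contains one of them. This has two consequences.

* For every dense type and every set $R$ with $|R|\le\sqrt\delta\,n$, the layer has an edge of that type avoiding $R$.
* The layer has a matching $M_Z$ inside $Z$ that covers all but $\delta n$ vertices of $Z$. To find it, apply Lemma 11 to $G[Z]$ with a parameter much smaller than $\delta$, and choose edges greedily in each cell.

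**Layer 2 ($2k$ choices).** Each vertex receives $a$ *reserve edges*. If at least $a$ of its first $k$ choices have all their heads in $W$, we take the first $a$ of these. Otherwise the vertex is *exceptional*, and we take $a$ fresh choices. Whp at most $\delta n$ vertices are exceptional.

Let $N[B]$ be the union of the reserve edges owned by $B$. Whp
$$
|N[B]|\ge(sa-2)|B|\qquad\text{whenever }|B|\le\delta_0n.\tag{9}
$$
Indeed, given the exceptional set, the reserve edges are independent with point probabilities $O(n^{-s})$. If a set of size $b$ violates (9), then at least $2b$ of its $sab$ heads repeat earlier ones. This has probability at most $(C'b/n)^{2b}$, with $C'=C'(a,r,\varepsilon)$. Multiplying by $\binom nb$ and summing over $1\le b\le\delta_0n$ gives $o(1)$.

For $B\subseteq V\setminus R$, define
$$
\sigma_R(B)=|N[B]\setminus R|-(sa-\theta)|B|.
$$
Call $R$ *safe* if $\sigma_R(B)\ge0$ for all such $B$ with $|B|\le\delta_0n$. By (9), the empty set is safe. If $R$ is safe, then every $v\notin R$ has a reserve edge avoiding $R$, since $a>\theta+1$. Also, by (9),
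$$
|B|\le\delta_0n\ \text{ and }\ |N[B]\setminus R|\le(sa-\theta)|B|\quad\Longrightarrow\quad|B|\le\frac{|R|}{\theta-2}.\tag{10}
$$

The next lemma is in the spirit of Friedman and Pippenger [9].

**Lemma 13 (repair).** *Assume (9). Let $R$ be a safe set with $r$ further vertices added, where $|R|\le\delta_0n/2$. Then there is a set $B\subseteq V\setminus R$, with $\sigma_R(B)\le0$ and $|B|\le|R|/(\theta-2)$, and a matching $M'$ of reserve edges owned by $B$, such that $M'$ covers $B$, avoids $R$, and $R\cup V(M')$ is safe.*

*Proof.* Among sets $B\subseteq V\setminus R$ with $|B|\le\delta_0n$ and $\sigma_R(B)\le0$, take a largest one. It may be empty. Its size is bounded by (10).

We show by induction that every $B'\subseteq B$ is covered by a matching of its own reserve edges avoiding $R$. Let $B'$ be nonempty. Since $\sigma_R(B')\ge-r$, its $sa|B'|$ head slots contain at least $(sa-\theta-r-1)|B'|$ distinct vertices outside $R\cup B'$. So at most $2(\theta+r+1)|B'|<a|B'|$ slots hold a vertex that is repeated or lies in $R\cup B'$.

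Some reserve edge $e$ therefore has no such slot. Let $v$ be its owner. Cover $B'\setminus\{v\}$ by induction, and add $e$ if $v$ is still uncovered. This constructs $M'$.

Let $R'=R\cup V(M')$, so that $|R'|\le2|R|$. Suppose that a set $B_1$ shows $R'$ to be unsafe. It is nonempty and disjoint from $B$, and $|B\cup B_1|\le\delta_0n$ by (10). Since $V(M')\subseteq N[B]$,
$$
\sigma_R(B\cup B_1)\le\sigma_R(B)+\sigma_{R'}(B_1)<0.
$$
This contradicts the choice of $B$. ∎

**Layer 3 ($k$ choices).** We will delete vertices from the cells adaptively, one at a time, and at most $\sqrt\delta\,n$ in total. In each cell we maintain a regular weight $g$ on the remaining clusters, supported on edges of $G$.

Initially, apply Lemma 12 with $\tilde g=g_0$. After each deletion, apply it to the restrictions of $g_0$ and of the current weight. The marginals of the latter are within $O_L(1/n)$ of 1, so each correction is at most $O_L(1/n)g_0$. The corrections total $O_L(\sqrt\delta)g_0$, and the restriction of $g_0$ always satisfies the hypotheses of Lemma 12. Hence at all times
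$$
g=(1\pm O_{r,\varepsilon}(\eta))g_0,\qquad g\le16/\varepsilon,\qquad\|g-1\|_\square=O_{r,\varepsilon}(\eta).\tag{11}
$$
The associated distributions satisfy $\nu_v(e)\le K/\deg_G(v)$ initially, and $\nu_v^{\rm new}\le e^{K/n}\nu_v^{\rm old}$ at each deletion.

We thin the choices of the vertices of $W$ by rejection sampling. Initially, an edge $e$ chosen by $v$ survives with probability $\nu_v(e)\deg_G(v)/K$. After each deletion, a surviving edge of a remaining vertex is kept with probability $e^{-K/n}\nu_v^{\rm new}(e)/\nu_v^{\rm old}(e)$.

We reveal only which choices survive, never their heads. By induction, given everything revealed, the surviving edges of the remaining vertices are independent, with the current laws $\nu_v$. Moreover, each edge independently survives the first test with probability exactly $1/K$, and each later test with probability exactly $e^{-K/n}$.

Call a remaining vertex of $W$ *starved* if it has fewer than $k_1$ surviving edges. There are at most $n$ deletions. So the number of vertices that are ever starved is stochastically dominated by a binomial variable with $n$ trials and success probability $\mathbb P(\operatorname{Bin}(k,e^{-K}/K)<k_1)$. Whp it is at most $\delta n$.

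### 5.4 The covering process

Reveal Layers 1 and 2, and assume the likely events above. We grow a matching $M$, initially empty, keeping $R=V(M)$ safe. Vertices entering $R$ are deleted from their cells. We abort if $|R|$ would exceed $\sqrt\delta\,n$.

A vertex outside $R$ is *urgent* if it is starved, or if it lies in $Z$ and is not covered by an edge of $M_Z$ disjoint from $R$. Every vertex of $W$ that enters $R$, other than through a balancing edge, is marked *unpaid*. We repeat the following operations while either is possible.

1. If there is an urgent vertex, add one of its reserve edges avoiding $R$. Then restore safety using Lemma 13.
2. If there are $r$ unpaid vertices, mark them paid and take the list of types given by (Balancing). For each type in turn, add a Layer 1 edge of that type avoiding $R$, called a *balancing edge*, and restore safety using Lemma 13.

**The process does not abort.** Consider a moment just after a repair. Let $x$, $y$ and $z$ count the edges added for urgent vertices, in repairs, and for balancing, respectively.

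The sets $B$ from successive repairs are disjoint subsets of $R$. Their union satisfies the hypotheses of (10). Therefore
$$
y\le|R|/(\theta-2).
$$
Each non-balancing edge creates at most $r$ unpaid vertices, so $z\le K(x+y)$.

An edge of $M_Z$ can first be hit only by a repair edge or by a reserve edge of an exceptional vertex. Indeed, any other added edge meets $Z$ at most in its owner, which was already urgent. Counting starved vertices, vertices missed by $M_Z$, and vertices in destroyed edges of $M_Z$, we get
$$
x\le2\delta n+r^2(y+\delta n).
$$
Combining these bounds,
$$
|R|=r(x+y+z)\le r(K+1)\Bigl((r^2+2)\delta n+\frac{(r^2+1)|R|}{\theta-2}\Bigr).
$$
By the choice of $\theta$ and $\delta$, this gives $|R|\le2r(K+1)(r^2+2)\delta n\le\sqrt\delta\,n/4$. The next edge and its repair increase $|R|$ to at most $2(|R|+r)<\sqrt\delta\,n$. So every operation can be carried out, and the process ends without aborting.

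**Completing the matching.** At the end there is no urgent vertex. So $M$, together with the edges of $M_Z$ disjoint from $R$, is a matching that covers exactly $Z\cup R$.

Since $r$ divides $n$ and $|W|$, it follows that $r$ divides $|R\cap W|$. Each paid $r$-set and its balancing edges take exactly $Q$ vertices from every cluster, a multiple of $r$ in total. Fewer than $r$ vertices are unpaid, so none is. Hence all remaining clusters have the same size.

No remaining vertex is starved. Given the history of the process, each therefore has at least $k_1$ independent edges drawn from a regular weight satisfying (11). By Proposition 8, whp each of the at most $L$ remaining cells has a perfect matching. Together with the edges already chosen, these form a perfect matching of $G_{4k}$. This proves Theorem 2. ∎
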